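\documentclass[10pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm,mathrsfs,geometry}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}{Theorem}[section]
\numberwithin{equation}{section}
\begin{document}
\title{Self-Gravitating Relativistic Fluids:\\ The Implosion of a Phase Boundary\\ and the Formation of Naked Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{The Implosion of a Phase Boundary}

In \cite{I} Christodoulou proposed, as a model of a collapsing stellar core, the perfect fluid with pressure $p=\max\{\rho-1,0\}$. For $\rho<1$, the \emph{soft phase}, the fluid is dust. For $\rho>1$, the \emph{hard phase}, it is a scalar field with timelike gradient. In spherical symmetry these two constituents behave in opposite ways. Dust forms naked singularities from an open set of smooth data \cite{C84}. The naked singularities of a scalar field \cite{C94} are unstable in the class of solutions of bounded variation \cite{C99}. In the two-phase model high densities occur only in the hard phase, so one might expect the model to obey weak cosmic censorship.

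The evolution is built up from phase boundaries. Their continuation and termination were studied in \cite{II}, and their formation in the transition from soft to hard in \cite{III}. Christodoulou and Lisibach \cite{CL} completed this local theory by treating the transition from hard to soft. Later work has dealt with the hard phase surrounded by vacuum \cite{FS,MS,HM}. To our knowledge, neither the arrival of a phase boundary at the center nor the question of cosmic censorship for the model has been treated.

The present paper shows that \emph{weak cosmic censorship fails in the spherically symmetric two-phase model}. For an open set of smooth, asymptotically flat data lying entirely in the soft phase, a phase boundary implodes onto the center. The density and the curvature blow up there, in view of distant observers (Theorem \ref{thm:naked}). We also find the sharp condition under which such an implosion is hidden. Let $R$ be the radius of the boundary, $\Gamma$ its Lorentz factor relative to the dust ahead of it, and $\rho_O$ the density of that dust at the point of arrival. In units where Newton's constant is $1$, the outcome is decided by the \emph{strength}
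\begin{align}\label{strength}
\kappa=4\sqrt{\pi(1-\rho_O)}\,\lim_{R\to0}R\,\Gamma .
\end{align}
For $\kappa<1$ the singularity is locally naked, and for $\kappa>1$ trapped spheres accumulate at it (Theorem \ref{thm:local}).

The mechanism is a relativistic version of Rayleigh's collapse of a cavity \cite{Ray}. The singularity is modeled on the scale invariant solutions of Roberts \cite{Rob}. The transition at $\kappa=1$ within that explicit family is known \cite{C93,Br,ONT}. What we show is that the family arises dynamically and stably. For comparison, the naked singularities of \cite{GHJ} are exactly self-similar fluid flows of small sound speed, whose stability in spherical symmetry is discussed as an open problem in \cite{LLZ}. The stability results \cite{Z,SZ} for the scalar field hold in a class of limited H\"older regularity.

Three limitations should be stated. All perturbations are spherically symmetric. The smooth soft data which we construct lead to small $\kappa$; we obtain all values of $\kappa$ only from data which already contain a phase boundary. Finally, our results concern the piecewise regular development of \cite{I,II,III}. The mass ratio tends to zero along the past light cone of our singularity, unlike in \cite{C94}, and a continuation as a weak solution, in the spirit of \cite{C93}, may well exist.

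We now write down the equations. We keep Newton's constant $G$ as a parameter and set $a=\sqrt{4\pi G}$. If a metric $g$ is a solution with constant $G>0$, then $Gg$ is a solution with constant $1$ and the same density. On the quotient the metric is $-\Omega^2du\,dv$, with $u$ retarded and $v$ advanced time, and $r$ is the area radius. With $m$ the Hawking mass we put
\[
\omega=\log\Omega,\qquad M=\frac m{2\pi},\qquad \mu=1+\frac{4r_ur_v}{\Omega^2}=\frac{a^2M}{r},\qquad f=\frac{\mu-a^2r^2}{(1-\mu)r}.
\]
In the soft phase the velocity is $-\nabla\tau$, where $4\tau_u\tau_v=\Omega^2$. In the hard phase it is $-\nabla\phi/\sigma$, where $\sigma^2=4\phi_u\phi_v/\Omega^2=2\rho-1$, and the equations are (see \cite{I}, \cite[Section 1]{CL})
\begin{gather}
rr_{uv}+r_ur_v=-\tfrac14\Omega^2(1-a^2r^2),\qquad \omega_{uv}=\tfrac14a^2\Omega^2(M/r^3-\sigma^2),\label{E1}\\
r\phi_{uv}+r_u\phi_v+r_v\phi_u=0,\label{E2}\\
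r_{uu}-2\omega_ur_u=-a^2r\phi_u^2,\qquad r_{vv}-2\omega_vr_v=-a^2r\phi_v^2.\label{E3}
\end{gather}
The scalar curvature of a hard region is $2a^2(2-\sigma^2)$.

Let $\theta^+=r\phi_v/r_v$, $\theta^-=r\phi_u/r_u$ and $\alpha^\pm=\theta^\pm+\phi$. To treat both null directions at once, let $(t,s)$ stand for either $(u,v)$ or $(v,u)$, and set
\[
n=r_t,\quad \ell=r_s,\quad \theta=\frac{r\phi_s}{\ell},\quad \bar\theta=\frac{r\phi_t}{n},\quad \alpha=\theta+\phi,\quad\bar\alpha=\bar\theta+\phi .
\]
Then $\sigma^2=-(1-\mu)\theta\bar\theta/r^2$, and where $\mu<1$ the equations become
\begin{gather}
r_s=\ell,\quad \phi_s=\ell\theta/r,\quad M_s=\ell\big(r^2+(1-\mu)\theta^2\big),\quad n_s=fn\ell,\quad \bar\alpha_s=-f\ell\bar\theta,\label{Fs}\\
\alpha_t=-fn\theta,\qquad \ell_t=fn\ell,\qquad M_t=n\big(r^2+(1-\mu)\bar\theta^2\big).\label{Ft}
\end{gather}

Smooth soft data evolve as dust until the density reaches $1$. On a spacelike segment $\Sigma$ of the curve $\rho=1$ the fluid turns hard, with $\phi=\tau$, $d\phi=d\tau$ and with the metric and $dr$ continuous. From the points at which $\Sigma$ turns null, timelike phase boundaries issue and advance into the dust. Across them the metric and $dr$ are again continuous. We take $(t,s)=(u,v)$ for an \emph{inner} boundary, which has the dust inside it, and $(t,s)=(v,u)$ for an \emph{outer} one. With $b=r_s/\tau_s$ and $\bar b=r_t/\tau_t$, so that $b\bar b=-(1-\mu)$, define on the boundary
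\[
y=\frac{\phi_s}{\tau_s}=\frac{b\theta}{r},\qquad x=\frac{\phi_t}{\tau_t}=\frac{\bar b\bar\theta}{r},\qquad z=\frac{\tau_t\,dt}{\tau_s\,ds}=\frac{1+\beta}{1-\beta}.
\]
Here $\beta\in(0,1)$ is the speed of the boundary relative to the dust. Conservation of energy and momentum gives the jump conditions (\cite[(4.5b)]{II}, recalled in \cite{CL})
\begin{align}\label{J}
y^2=\rho+(1-\rho)z,\qquad x^2=\rho+(1-\rho)/z ,
\end{align}
where $\rho<1$ is the density on the soft side. They imply
\begin{align}\label{J2}
z\ge y^2>1,\qquad \sqrt\rho\le x\le1,\qquad 1-x^2=\frac{y^2-1}{z},\qquad \sigma^4=1+\rho(1-\rho)\frac{(z-1)^2}{z}.
\end{align}
By the \emph{development} of the data we mean the spacetime obtained from these rules. It is required to have locally bounded density, $\rho<1$ inside its soft regions and $\sigma>1$ inside its hard regions.

The following identities will control both the persistence of the hard phase and the approach to self-similarity. Part (ii) plays the role of the barrier function of \cite{III,CL}.

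\begin{proposition}\label{prop}
In the hard phase let
\[
w=r\phi_{vv}+2r_v\phi_v-2r\omega_v\phi_v,\qquad q=r^3(\sigma^2+\tfrac13)-M .
\]
(i) These functions satisfy the linear system
\begin{align}\label{wq}
w_u=\frac{3a^2\Omega^2\phi_v}{4r^2}\,q,\qquad q_v=\frac{4r^2\phi_u}{\Omega^2}\,w .
\end{align}
(ii) Where $r_v>0>r_u$, set $W=w/r_v^2$. Along outgoing rays $W=d\alpha^+/dr-a^2(\theta^+)^3/r$. At a point where $\sigma=1$, $\phi_v>0$, $W>0$ and $(1-\mu)W^2>4$, we have $\sigma_v>0$.
\end{proposition}

\begin{proof}
Write $w=(r\phi_v)_v+r_v\phi_v-2\omega_vr\phi_v$. Using $(r\phi_v)_u=-r_v\phi_u$ and \eqref{E3} we get
\[
w_u=r\phi_v\big(a^2\phi_u\phi_v+r_{uv}/r-2\omega_{uv}\big).
\]
By \eqref{E1}, $r_{uv}/r=\frac14a^2\Omega^2(1-M/r^3)$, so the bracket equals $\frac34a^2\Omega^2q/r^3$. Next, $r^3\sigma^2=4(r\phi_u)(r^2\phi_v/\Omega^2)$, while $(r\phi_u)_v=-r_u\phi_v$ and $(r^2\phi_v/\Omega^2)_v=rw/\Omega^2$. Therefore
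\[
(r^3\sigma^2)_v=\frac{4r^2}{\Omega^2}\big(\phi_uw-r_u\phi_v^2\big).
\]
Since $M_v=r^2r_v-4r^2r_u\phi_v^2/\Omega^2$, part (i) follows.

The formula for $W$ follows from \eqref{E3}. At a point where $\sigma=1$, the last display reads
\[
r^3\frac{d\sigma^2}{dr}+3r^2=(1-\mu)(\theta^+)^2+\frac{r^3W}{\theta^+}\ \ge\ 3r^2\Big(\frac{(1-\mu)W^2}{4}\Big)^{1/3},
\]
by the inequality of the arithmetic and geometric means. This proves (ii).
\end{proof}

We can now pose the problem to be solved.

\medskip
\emph{Follow an inner phase boundary until it reaches the center, determine the solution up to the outgoing null cone of the point of arrival, and decide whether, starting from smooth soft data, that cone can extend to infinity.}

\section{Existence and Uniqueness of the Phase Boundaries}

The results of this section are close to those of \cite{II,III}. We prove them because we need continuous dependence on the data and on $a$, down to $a=0$. The reduction to an evolution equation for $\alpha$ follows \cite{C86}.

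Fix a smooth dust solution with $r>0$ and $\mu<1$, in null coordinates $(t,V)$. We regard it as defined also where $\rho>1$. The hard phase is described in coordinates $(t,s)$, with the same $t$. The boundary is $V=V(t)$ on the soft side and $s=S(t)$ on the hard side, and the hard phase occupies $s\ge S(t)$. On the boundary we write $R$ for $r$ and $\phi_*$ for $\phi$.

A \emph{state} at time $t$ consists of two functions $\alpha,\ell$ of $s$ on a compact interval and three numbers $S,V,\phi_*$. The functions belong to a space $X$, which is either some $C^j$, $j\ge1$, or the space of Lipschitz functions. A state determines $y=b(\alpha(S)-\phi_*)/R$, and then $z$ and $x$ by \eqref{J}. It determines $r,\phi,M,n,\bar\alpha$ by integration of \eqref{Fs} from $s=S$. There $r,M,n$ take their soft values, $\phi=\phi_*$ and $\bar\theta=Rx/\bar b$. The evolution is
\begin{align}\label{ODE}
\alpha_t=-fn\theta,\quad \ell_t=fn\ell,\quad V'=\frac{\tau_t}{\tau_Vz},\quad \ell(S)S'=r_VV',\quad \phi_*'=\tau_t\Big(x+\frac yz\Big).
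\end{align}
A state is \emph{regular} if $r$, $1-\mu$ and $\ell/r_V$ are positive and $\rho<1<y$ at the boundary.

\begin{lemma}\label{lem:reg}
A regular state has a unique local evolution, which solves the hard phase equations and the jump conditions. It depends continuously on the state, on the dust solution and on $a\ge0$. It can be continued as long as, on $s\ge S(t)$, the values of $\alpha,\ell,r,\phi,M,n$ and the boundary point stay in a compact part of the regular range. The solution for $S(t)\le s\le s'$ depends only on the data with $s\le s'$.
\end{lemma}

\begin{proof}
The equations \eqref{Fs} can be integrated to both sides of $S$, so we may work on a fixed interval. Evaluation at $S$ is Lipschitz on bounded subsets of $X\times\mathbb R$. Hence \eqref{ODE} is a locally Lipschitz ordinary differential equation in $X^2\times\mathbb R^3$. This gives existence, uniqueness and continuous dependence. Restriction to a smaller interval containing $S$ maps solutions to solutions. This gives the last statement, and it allows us to discard the labels $s<S(t)$ at any time. Differentiating the first two equations in $s$ gives linear inequalities for the highest derivatives of $\alpha$ and $\ell$. The continuation criterion and the persistence of smoothness follow.

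It remains to recover the field equations. We have $(r_t)_s=n_s$, and $r_t=R'-\ell S'=n$ at $S$, so $r_t=n$. Next, $(\ell\theta)_t=-\ell\phi_t$, which is \eqref{E2}. Thus $r\phi_t/n$ satisfies the same equation in $s$ as $\bar\theta$, and the two agree at $S$ by the equation for $\phi_*$. The defect $E=M_t-n(r^2+(1-\mu)\bar\theta^2)$ satisfies $E_s=-a^2\ell\theta^2E/r$. In the dust
\begin{align}\label{dustM}
M_V=r_Vr^2\rho\,(1-\bar b/b),\qquad M_t=r_tr^2\rho\,(1-b/\bar b).
\end{align}
Differentiating $M$ along the boundary on both sides and using \eqref{J}, we find $E=0$ at $S$. Hence $E\equiv0$. With $\Omega^2=-4n\ell/(1-\mu)$, the equation for $\ell_t$ and the two mass equations give the first of \eqref{E1} and \eqref{E3}. The second of \eqref{E1} follows from the Bianchi identity.
\end{proof}

With $S$ held fixed, the same argument solves the characteristic initial value problem.

Let now $\Sigma$ be a spacelike segment of the curve $\rho=1$. To solve in its domain of dependence, label both families of null rays by a regular parameter along $\Sigma$. Then \eqref{Fs} and the first two of \eqref{Ft} form a semilinear hyperbolic system with data on the diagonal. This system remains regular at a null end point of $\Sigma$, where $\ell$ or $n$ vanishes. Its solution is therefore smooth up to the end points and depends continuously on the data and on $a$.

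Let $N=(0,0)$ be an end point at which $\Sigma$ is tangent to $\partial_t$. Normalize the coordinates so that $\tau_t=\tau_V=\frac12$ at $N$. We call $N$ \emph{nondegenerate} if
\begin{align}\label{nondeg}
1-\rho=A(ht^2-V)+O(|t|^3+|tV|+V^2),\qquad A>0,\quad h>0 .
\end{align}
Near $N$ we take $s=-t$ as the parameter on $\Sigma$. On the null ray $t=0$ the solution just described gives smooth data $\alpha_0(s)$ and $\ell=sk_0(s)$, with $k_0(0)=2hr_V(N)$.

\begin{lemma}\label{lem:form}
A unique phase boundary issues from a nondegenerate point $N$, in the class of solutions for which $\alpha$ and $\ell/s$ are bounded in $C^1$. It satisfies
\[
S\sim\tfrac12t,\qquad V\sim\tfrac14ht^2,\qquad 1-\rho\sim\tfrac34Aht^2,\qquad y-1\sim\tfrac34At .
\]
The state is regular on $s\ge S(t)$ for small $t>0$. The state and $x$ are Lipschitz in $t$ up to $t=0$, and $\sigma_s>0$ near $N$. The solution depends continuously on the dust solution and on $a\ge0$.
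\end{lemma}

\begin{proof}
Write $\ell=sk$, so that $k_t=fnk$. Let $\alpha_1$ and $k_1$ be the values of $-fn\theta$ and $fnk$ in the initial state. Substitute
\begin{gather*}
\alpha=\alpha_0+t\alpha_1+t^{3/2}\tilde\alpha,\qquad k=k_0+tk_1+t^{3/2}\tilde k,\qquad \phi_*=\tau(N)+\tfrac12t+t^{3/2}\tilde\phi,\\
S=t\tilde S,\qquad V=ht^2\tilde V .
\end{gather*}
Then $y=1+\gamma_1S+\gamma_2t+O(t^{3/2})$ for certain constants $\gamma_1,\gamma_2$. To find $\gamma_2$, write $y=\theta/\theta_d$ with $\theta_d=r\tau_V/r_V$. At $N$ we have
\[
\theta_t=-fn\theta-\tau_t,\qquad (\theta_d)_t=-fn\theta_d-\tau_t-\theta_d\tau_t\Box\tau .
\]
The continuity equation gives $\Box\tau=\rho_t+\rho_V=A$ at $N$. Hence $\gamma_2=A/2$. The same linear expansion holds along $\Sigma$, where $y=1$ and $s=-t$. Hence $\gamma_1=\gamma_2$. It follows that
\[
\frac1z=\frac{1-\rho}{y^2-\rho}=ht\,\frac{1-\tilde V}{1+\tilde S}+O(t^{3/2}),
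\]
and \eqref{ODE} becomes
\begin{gather*}
t\tilde V'=-2\tilde V+\frac{1-\tilde V}{1+\tilde S}+O(t^{1/2}),\qquad t\tilde S'=-\tilde S+\frac{1-\tilde V}{2\tilde S(1+\tilde S)}+O(t^{1/2}),\\
t(\tilde\alpha,\tilde k,\tilde\phi)'=-\tfrac32(\tilde\alpha,\tilde k,\tilde\phi)+O(t^{1/2}).
\end{gather*}
The error terms also have Lipschitz constant $O(t^{1/2})$ in the new unknowns. Without them, the first two equations have the stationary point $(\tilde V,\tilde S)=(\frac14,\frac12)$. The linearization there is $-\frac13\left(\begin{smallmatrix}8&1\\2&7\end{smallmatrix}\right)$, with eigenvalues $-2$ and $-3$.

Let $\xi$ be the deviation of the five unknowns from $(\frac14,\frac12,0,0,0)$. It satisfies
\[
t\xi'=\mathcal L\xi+\mathcal N(\xi)+t^{1/2}\mathcal F(t,\xi),
\]
where $\mathcal L$ has negative spectrum, $\mathcal N$ vanishes to second order, and $\mathcal F$ is bounded and Lipschitz in $\xi$. For small $t_0$, the map
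\[
\xi\mapsto\int_0^t(t/t')^{\mathcal L}\big(\mathcal N(\xi)+t'^{1/2}\mathcal F(t',\xi)\big)\frac{dt'}{t'}
\]
is a contraction of a small ball of continuous functions on $[0,t_0]$. This gives existence, continuous dependence and the asymptotics. Since $t\xi'$ is bounded, it also gives the Lipschitz bounds, that for $x$ by \eqref{J2}. At $N$ the $s$-derivatives of $r,\phi,M,\bar\theta$ vanish together with $\ell$. So $(\sigma^2)_s=\gamma_1>0$ there.

Consider any other boundary issuing from $N$. It lies in $\rho<1$, so $0\le\tilde V\le1+o(1)$. The equation for $S$ gives $\tilde S^2=\tilde V(1+o(1))$. Since $\int dt/z=O(V)$, the unknowns $\tilde\alpha,\tilde k,\tilde\phi$ tend to zero. Hence
\[
t\tilde V'=1-\sqrt{\tilde V}-2\tilde V+o(1).
\]
The main term is strictly decreasing in $\tilde V$ and vanishes at $\frac14$. A solution which stays in $[0,2]$ as $\log t\to-\infty$ must therefore tend to $\frac14$. So this solution lies in the ball above, and it coincides with the one constructed.
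\end{proof}

\section{The Local Form of the Singularity}

In this section $(t,s)=(u,v)$, so that $\theta=\theta^+$ and $\bar\theta=\theta^-$. Let $K\ge3$ and $0<a\le K$. We say that data on an outgoing cone $u=u_0$, with an inner boundary at radius $R_0$, are \emph{$K$-focusing} if the following two conditions hold.
\begin{enumerate}
\item[(a)] With $u$ equal to proper time at the center, the dust solution is smooth on the set $u_0\le u\le u_0+3R_0$, $r\le R_0$, center included. On this set
\[
0\le\rho\le1-K^{-1},\qquad |b-1|+|\bar b+1|+|r_u+\tfrac12|\le Kr .
\]
\item[(b)] The value $\theta_0$ of $\theta$ at the boundary lies in $[K^{-1},K]$. The hard phase data are smooth on the segment $R_0\le r\le R_0+R_0^2$, and there $2+K^{-1}\le W\le K$.
\end{enumerate}
Near a regular center with $\rho<1$, condition (a) always holds for some $K$. A vacuum cavity is allowed. Throughout this section $R_0\le R_K$, where $R_K$ is small and depends only on $K$. The constants also depend only on $K$, unless we say otherwise. By \eqref{dustM}, $0\le M\le r^3$ in the dust.

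We take $v$ affine on the initial segment, with $r_v=\frac12$ at the boundary. On the segment
\begin{align}\label{dtheta}
\frac{d\theta}{dr}=W+\frac{a^2\theta^3-\theta}{r},
\end{align}
and $d\log r_v/dr=-a^2\theta^2/r$. Hence, on the segment,
\begin{align}\label{init}
\theta=\theta_0+O(R_0),\qquad r_v=\tfrac12+O(R_0),\qquad \tfrac12+\tfrac1{5K}\le w\le K .
\end{align}

\begin{lemma}\label{lem:focus}
The boundary reaches the center at a point $O$, where it meets an incoming null ray $C^-$ issuing from the initial segment. Between the boundary and $C^-$ we have $\sigma>1$. There are constants $c=\theta_0+O(R_0)$, $\phi_O=\phi_*(u_0)+O(R_0)$ and $\lambda=\frac12+O(R_0)$ such that along $C^-$
\begin{gather*}
\theta=c+O(r),\qquad \bar\theta=O(r),\qquad \phi=\phi_O+O(r),\qquad r_v=\lambda+O(r^2),\qquad \mu=O(r^2),\\
0\le q\le Cr^2,\qquad \tfrac12+\tfrac1{5K}\le w\le C|\log r| .
\end{gather*}
On the boundary $\theta=c+O(R)$, and $c=2\sqrt{1-\rho_O}\,\lim R\Gamma$.
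\end{lemma}

\begin{proof}
We solve in the region $\mathscr T$ given by $S(u)\le v\le S(u)+NR(u)^3$, with $N$ fixed below. We make the bootstrap assumptions $\frac1{2K}\le\theta\le2K$ and $\frac14\le r_v\le1$.

On the boundary $z\ge y^2\ge(3KR)^{-2}$. By \eqref{ODE},
\[
R'=r_u\Big(1+\frac{b}{\bar bz}\Big)=-\tfrac12+O(R),\qquad 0<S'\le C_1R^2,
\]
where $C_1$ does not depend on $N$. Take $N=2C_1$. Then $S+NR^3$ is decreasing. So every incoming ray in $\mathscr T$ comes from the initial segment and stays in $\mathscr T$ on the way.

We integrate \eqref{Fs} from the boundary over an interval of length at most $NR^3$. This gives
\[
r=R+O(R^3),\quad 0\le M\le CR^3,\quad f=O(R),\quad r_u=-\tfrac12+O(R),\quad -CR\le\bar\theta<0 .
\]
Along incoming rays we then have
\[
\frac{d\theta}{dr}=-\frac{\bar\theta}{r}-f\theta=O(1),\qquad \frac{d\phi}{dr}=\frac{\bar\theta}r=O(1),\qquad \frac{d\log r_v}{dr}=f=O(r).
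\]
Together with \eqref{init} this improves the bootstrap assumptions. By Lemma \ref{lem:reg} the solution continues until $R=0$, which happens before $u_0+3R_0$. The ray $v=\lim S$ is $C^-$. It lies in $\mathscr T$, and the first five estimates follow.

In $\mathscr T$ the derivatives $\phi_u$ and $\phi_v$ are positive, so the coefficients of \eqref{wq} are positive. On the boundary $q\ge r^3/3$, because $\sigma\ge1$ and $M\le r^3$. On the initial segment $w>0$. Picard iteration in \eqref{wq} shows that $q\ge0$ in $\mathscr T$ and that $w$ is nondecreasing in $u$. Hence $W\ge2+\frac1{2K}$, while $\mu=O(R_0^2)$. Proposition \ref{prop}(ii) then gives $\sigma>1$ off the boundary.

Since $r^3\sigma^2=(1-\mu)r\theta|\bar\theta|$, we have $q\le Cr^2$. Then $w_u=O(1/r)$, so $w\le C|\log r|$. By \eqref{dtheta}, $\theta$ varies by $O(R^2)$ between the boundary and $C^-$. Finally $Ry\to c$, $y^2\sim(1-\rho_O)z$ and $z\sim4\Gamma^2$.
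\end{proof}

We define $\kappa=ac$. For $G=1$ this agrees with \eqref{strength}.

We turn to the future of $C^-$. Translate $\phi$ so that $\phi_O=0$. Translate and rescale $v$ so that $v=0$ on $C^-$ and $\lambda=\frac12$. Choose $u$ so that $\Omega=1$ on $C^-$ and $u=0$ at $O$. On $C^-$ we then have $r_u=-\frac12+O(u^2)$. Let $u_1\in[u_0,0)$, and take $v$ affine on the cone $u=u_1$, so that $\Omega=1$ there as well. Suppose that
\begin{align}\label{hyp}
\tfrac12+\tfrac1{6K}\le w\le|u_1|^{-1/2}\qquad\text{for } u=u_1,\quad 0\le v\le v_1\le|u_1| .
\end{align}
By \eqref{init} this holds for $u_1=u_0$ and $v_1=R_0^2$. By Lemma \ref{lem:focus} and local existence near $C^-$, it also holds for every later $u_1$, provided $v_1$ is small enough. Set
\[
L=v-u,\qquad Y=r\cosh a\phi,\qquad Z=a^{-1}r\sinh a\phi .
\]
Then $r^2=Y^2-a^2Z^2$ and $r^2d\phi=Y\,dZ-Z\,dY$. The Roberts solution is $\Omega=1$, $Y=L/2$, $Z=cv/2$. We measure the distance from it by
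\[
\mathcal E=|\omega|+|d(Y-L/2)|+|d(Z-cv/2)|+L^{-1}\big(|Y-L/2|+|Z-cv/2|\big).
\]

\begin{lemma}\label{lem:rob}
Let $0<\gamma<1$, and let $|u_1|$ be small depending only on $K$ and $\gamma$. Then the hard phase solution exists in
\[
\mathscr D_\gamma=\{u_1\le u<0,\ \ 0\le v\le v_1,\ \ L-\kappa v\ge\gamma L\}.
\]
It satisfies $\sigma>1$ and $r_u<0$ there. With $C$ depending only on $K$ and $\gamma$,
\[
\mathcal E\le CL^{1/2},\qquad |w|\le CL^{-1/2},\qquad |q|\le CL^{3/2}.
\]
\end{lemma}

\begin{proof}
Apply \eqref{E1}--\eqref{E3} to the functions $re^{\pm a\phi}$. This gives
\begin{gather}
Y_{uv}=QY,\qquad Z_{uv}=QZ,\qquad Q=\frac{a^2\Omega^2}4\Big(\frac q{r^3}+\frac23\Big),\qquad \omega_{uv}=\frac{a^2\Omega^2}4\Big(\frac13-\frac q{r^3}\Big),\label{YZ1}\\
(\Omega^{-2}Y_v)_v=\Omega^{-2}aw\sinh a\phi,\qquad (\Omega^{-2}Z_v)_v=\Omega^{-2}w\cosh a\phi .\label{YZ2}
\end{gather}
By Lemma \ref{lem:focus}, $\mathcal E=O(|u|)$ on $C^-$.

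The set $\mathscr D_\gamma$ is a union of rectangles with past corner $(u_1,0)$. On such a rectangle assume that $\mathcal E\le\delta$, where $\delta$ is small depending on $K$ and $\gamma$. Then $r$ is comparable to $L$, the function $\phi$ is bounded, and
\[
r^2\phi_u=\tfrac14cv+O(\delta L),\qquad r^2\phi_v=\tfrac14c|u|+O(\delta L).
\]
So \eqref{wq} gives, with a constant $C_0$ independent of $\delta$,
\[
|w_u|\le C_0L^{-3}|q|,\qquad |q_v|\le C_0(v+\delta L)|w| .
\]
Fix $\delta$ so that also $2C_0^2\delta\le1$. With $\xi=v/L\in[0,1]$ define
\[
\hat w=BL^{-1/2}e^{C_0^2\xi},\qquad \hat q=C_0(\xi+\delta)L^2\hat w .
\]
Since $\xi_u=\xi/L$ and $\xi_v\ge0$,
\[
\hat w_u=\big(\tfrac12+C_0^2\xi\big)\frac{\hat w}L\ge C_0L^{-3}\hat q,\qquad \hat q_v\ge\frac{3\hat q}{2L}\ge C_0(v+\delta L)\hat w .
\]
If $B$ is large, depending on $K$ and $\gamma$, then $|w|\le\hat w$ on $u=u_1$ and $|q|\le\hat q$ on $v=0$. By comparison, both inequalities hold throughout the rectangle. These are the stated bounds for $w$ and $q$.

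It follows that $Q$ and $\omega_{uv}$ are $O(L^{-3/2})$. Integration from $u=u_1$ gives $\omega_v=O(L^{-1/2})$, and hence $\omega=O(L^{1/2})$. Integration of \eqref{YZ1} and \eqref{YZ2} from $v=0$ then gives $\mathcal E\le CL^{1/2}$. As $L\le2|u_1|$, this improves the assumption $\mathcal E\le\delta$. These bounds, with the second of \eqref{E1}, control the semilinear system \eqref{E1}, \eqref{E2} on each compact rectangle. So the solution exists in all of $\mathscr D_\gamma$. For the Roberts solution $r_u\le-\frac12$, and hence $r_u<0$ for ours.

Suppose that $\sigma\le1$ somewhere. Choose such a point $P$ with $u+v$ minimal. It does not lie on $C^-$, and $\sigma(P)=1$. In the past of $P$ the derivatives $\phi_u,\phi_v$ are positive. As in Lemma \ref{lem:focus}, we conclude that $q\ge0$ and $w\ge\frac12+\frac1{6K}$ there. At $P$ the inequality $q\ge0$ gives $\mu\le\frac43a^2r^2$, and so $r_v>0$. By \eqref{E3}, $r_v/\Omega^2$ is nonincreasing in $v$, so $r_v\le\frac12+CL^{1/2}$. Thus $(1-\mu)W^2>4$ at $P$. Proposition \ref{prop}(ii) gives $\sigma_v(P)>0$, which contradicts the choice of $P$.
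\end{proof}

We can now describe the outcome of the implosion.

\begin{theorem}\label{thm:local}
For $K$-focusing data with $R_0\le R_K$, the phase boundary reaches the center at a point $O$, with a strength $\kappa>0$ which depends continuously on the data. Every value of $\kappa$ occurs for some $K$. Near $O$, in each wedge $v\ge0$, $u<0$, $L-\kappa v\ge\gamma L$, the fluid is hard and
\begin{gather*}
r^2=\tfrac14(L^2-\kappa^2v^2)+O(L^{5/2}),\qquad \Omega=1+O(L^{1/2}),\\
\mu=\frac{\kappa^2|u|v}{L^2-\kappa^2v^2}+O(L^{1/2}),\qquad \sigma^2=\frac{4c^2|u|v}{(L^2-\kappa^2v^2)^2}+O(L^{-3/2}).
\end{gather*}
In particular, the density and the scalar curvature blow up at $O$ like $r^{-2}$ along the rays of constant $v/|u|>0$ in the wedge. Moreover:
\begin{enumerate}
\item If $\kappa<1$, there are no trapped spheres near $O$. Up to a segment $u=0$, $0<v\le v_1$ of the outgoing cone of $O$, the metric extends continuously and the density is locally bounded.
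\item If $\kappa>1$, every outgoing cone with $u<0$ close to $0$ contains trapped spheres, and these accumulate at $O$.
\end{enumerate}
\end{theorem}

\begin{proof}
The expansions follow from Lemmas \ref{lem:focus} and \ref{lem:rob}, with $u_1$ chosen according to $\gamma$. The value of $\theta$ on the boundary at a given radius $R>0$ depends continuously on the data, by Lemma \ref{lem:reg}. It converges uniformly to $c$ as $R\to0$. So $\kappa$ is continuous. Now take $W\equiv3$ and let $\theta_0$ range over $[K^{-1},K]$. Since $c=\theta_0+O(R_0)$, every value of $\kappa$ is attained when $K$ is large and $R_0$ is small.

Lemma \ref{lem:rob} also gives
\[
4rr_v=L-\kappa^2v+O(L^{3/2}).
\]
If $\kappa<1$, take $\gamma=1-\kappa$. Then $\mathscr D_\gamma$ is the whole rectangle, and $r_v>0$ near $O$. The bounds on $dY$ and $dZ$, together with $\omega_u=O(|u|^{-1/2})$, give the extension to $u=0$. If $\kappa>1$, fix $\xi\in(\kappa^{-2},\kappa^{-1})$ and take $\gamma=1-\kappa\xi$. On the line $v=\xi L$, both $r_u$ and $r_v$ are negative for small $L$.
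\end{proof}

\noindent\emph{Remark.} By Raychaudhuri's equation, none of the cones in the second case reaches infinity. In the first case $\limsup\mu=\frac12(1-\sqrt{1-\kappa^2})>0$ at $O$. For $\kappa=1$ the theorem gives convergence to the critical Roberts solution.

\section{Naked Singularities from Smooth Soft Data}

We first construct a suitable solution with $a=0$, and then perturb it. In Minkowski space let $u=T-r$ and $v=T+r$, where $T$ is inertial time. In the region $u\le v<0$ consider the dust flow
\[
\tau=-\sqrt{uv},\qquad \eta=-\log|\tau|,\qquad \chi=\tfrac12\log(u/v),\qquad \rho=e^{3(\eta-H(\chi))}.
\]
Its flow lines are the lines of constant $\chi$. We have $u=-e^{\chi-\eta}$, $v=-e^{-\chi-\eta}$ and
\begin{align}\label{milne}
\tau_u=\tfrac12e^{-\chi},\qquad \tau_v=\tfrac12e^{\chi},\qquad (r\tau)_{uv}=-\frac{3r}{4|\tau|},\qquad (r\tau)_{vv}=\tau_v+r\tau_{vv}\ge\tfrac12e^\chi .
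\end{align}
The function $H$ is smooth on an interval $[0,\chi_{\max})$ and constant near $0$. The function $e^{-3H}$ is to extend smoothly by zero beyond $\chi_{\max}$. The curve $\rho=1$ is the graph $\eta=H(\chi)$. We require
\[
|H'|<1\ \text{ on }(\chi_-,\chi_+),\qquad H'(\chi_\pm)=\pm1,\qquad H''(\chi_\pm)>0,\qquad H'>1\ \text{ on }(\chi_+,\chi_{\max}).
\]
The part of the graph over $[\chi_-,\chi_+]$ is then a spacelike segment $\Sigma$, with nondegenerate end points $N^\pm=(u_\pm,v_\pm)$.

We choose $H$ in two stages. First fix it on a neighborhood of $[\chi_+,\chi_{\max})$, and apply Lemma \ref{lem:form} at $N^+$. Take $\chi_1<\chi_+$ close to $\chi_+$. The outgoing ray from the point of $\Sigma$ over $\chi_1$ then meets the outer boundary at a point $E$. Let $\mathscr S$ be the segment of this ray between $v=v_+$ and $E$. By Lemma \ref{lem:form}, if $\chi_1$ is close enough to $\chi_+$, then $\sigma_s>0$ in the hard region with $v\ge v_+$ up to this ray, and
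\begin{align}\label{margin}
\sigma>1\ \text{ on }\mathscr S,\qquad \rho<1\ \text{ and }\ y\sqrt\rho>1\ \text{ at }E .
\end{align}
These facts depend only on the restriction of $H$ to $[\chi_1,\chi_{\max})$, which we now fix. After a dilation we may assume $H(\chi_1)=\chi_1$, so that $\mathscr S$ lies on $u=-1$.

Next let $0<\varepsilon\ll\delta\ll1$. Extend $H$ to the left in such a way that $\chi_-=\varepsilon$ and
\[
0\le H-\chi\le\varepsilon\ \text{ on }[\varepsilon,\chi_1],\qquad H'<-1\ \text{ on }[\varepsilon/2,\varepsilon),\qquad H\ge1\ \text{ on }[0,\varepsilon/2].
\]
The part of $\Sigma$ with $\chi\le\chi_1$ then lies in the strip $-1\le u\le-1+\varepsilon$, and $r(N^-)\le2\varepsilon$. In the region $u\le-\frac12$ the curve $\rho=1$ consists of $\Sigma$ and two timelike arcs. Constants written $C$ in this section depend only on the restriction of $H$ fixed in the first stage.

\begin{lemma}\label{lem:flat}
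Let $a=0$, let $\delta$ be small, and let $\varepsilon$ be small depending on $\delta$.
\begin{enumerate}
\item On every incoming ray issuing from $\Sigma$, those from the end points included, $\alpha^+_s>2r_s$. Here $s$ is a regular parameter on $\Sigma$, increasing outward.
\item The inner boundary issuing from $N^-$ is regular until it reaches the center. It does so at a retarded time in $(-1,-1+\delta)$, at a point where $0<\rho<1$. Along it $\theta^+$ has a positive limit, and $\phi_*=-1+O(\delta)$.
\item On the outgoing rays with $u\ge-1$ issuing from $\Sigma$ or from the inner boundary,
\[
-C\le\alpha^-\le\alpha^-|_{\mathscr S}+C\delta .
\]
Moreover $\alpha^-|_{\mathscr S}\ge-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $a=0$ we have $f=0$. So $\alpha^+=2(r\phi)_v$ is constant along incoming rays, and $\alpha^-=-2(r\phi)_u$ is constant along outgoing rays. On $\Sigma$ they equal $2(r\tau)_v$ and $-2(r\tau)_u$. Along $\Sigma$ we have $u'\le0\le v'$, and these do not vanish together. By \eqref{milne},
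\[
\alpha_s^+-2r_s=2(r\tau)_{uv}\,u'+\big(2(r\tau)_{vv}-1\big)v'>0 .
\]
This is the first statement.

Consider the inner boundary for $u\le-1+\delta$. Since $dv/du=e^{-2\chi}/z<1$, its radius decreases, and so $R\le2\varepsilon$. The incoming ray through one of its points comes from a point of $\Sigma$ with $\chi<\chi_1$. Denote the retarded time and the radius of that point by $u_\Sigma$ and $r_\Sigma$. By \eqref{ODE} and \eqref{J2},
\[
(\tau-\phi_*)'=\tau_u\Big(1-x-\frac{y-1}z\Big)=\tau_u\,\frac{(y-1)(y-x)}{(1+x)z}\ge0 .
\]
As $\phi_*=\tau$ at $N^-$, we obtain
\begin{align}\label{growth}
(y-1)Re^\chi=\theta^+-2R\tau_v=-2\int_{u_\Sigma}^u(r\tau)_{uv}\,du'+\tau-\phi_*\ \ge\ \tfrac32\,(r_\Sigma^2-R^2).
\end{align}
So $y$ cannot return to $1$.

Nor can $\rho$ reach $1$. At a first such point we would have $1/z=0$, so the boundary would be tangent to $\partial_u$. But $H'<-1$ there, so $\rho_u<0$. Then $\rho$ would be decreasing along the boundary, which is impossible at a first point with $\rho=1$. By Lemma \ref{lem:reg}, the boundary continues as long as $R>0$.

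Once $u\ge-1+\delta/2$, we have $r_\Sigma\ge\delta/5$. Then \eqref{growth} gives $y\ge2$, if $\varepsilon$ is small. Hence $z\ge4$ and $R'\le-\frac38$. The center is therefore reached before $u=-1+\delta$. At that point $\eta=O(\delta)$ and $H\ge1$, so $0<\rho<1$. Since $0<\phi_*'\le1$, the function $\phi_*$ converges and equals $-1+O(\delta)$. Thus $\theta^+=\alpha^+-\phi_*$ converges, and its limit is positive by \eqref{growth}.

The function $-2(r\tau)_u$ is increasing in $v$ and equals $-1$ at $u=v=-1$. This gives $\alpha^-|_{\mathscr S}\ge-1$. It also gives the third statement for the rays issuing from $\Sigma$, since these start at $u\le-1+\varepsilon$ and at a smaller $v$ than the ray $u=-1$. On the inner boundary $\alpha^-=\phi_*+Rx/\bar b=-1+O(\delta)$.
\end{proof}

We pose initial data on $\mathbb R^3$, with metric $(1-\mu)^{-1}dr^2+r^2g_{S^2}$ and with a second fundamental form having only a radial component. The free data are a smooth radial density, supported in a fixed ball, and a smooth radial velocity field on that ball. The constraints determine the mass and the second fundamental form. Outside the ball the data are those of the Schwarzschild solution. We give the free data the $C^\infty$ topology.

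\begin{theorem}\label{thm:naked}
Let $G=1$. There is a nonempty open set of smooth, spherically symmetric, asymptotically flat initial data on $\mathbb R^3$, lying entirely in the soft phase, whose developments have the following properties.
\begin{enumerate}
\item A hard region forms, bounded by a spacelike segment and two timelike phase boundaries. The inner boundary reaches the center at a point $O$, with strength $0<\kappa<1$. The density and the scalar curvature blow up at $O$ as in Theorem \ref{thm:local}.
\item There are no trapped spheres, and every outgoing null cone extends to future null infinity. In particular, arbitrarily large curvature is visible from infinity.
\item The outgoing null cone of $O$ is the future boundary of the maximal development. It reaches future null infinity at finite retarded time, so future null infinity is incomplete.
\end{enumerate}
The open set can be chosen so that the initial density is as small as we wish.
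\end{theorem}

\begin{proof}
As reference data we take those of the flow above at a large negative time $T$, on a ball slightly larger than the support of $\rho$. Their density is as small as we wish. We prove the assertions for all small $a>0$ and all free data close to the reference data. Fixing $a$ and rescaling then gives the theorem. The parameters are chosen in the order $\delta$, $\varepsilon$, $K$, $R_0$, and last of all $a$ and the neighborhood of the reference data.

\emph{Step 1: the region away from $O$.} The dust solution is obtained by integrating $r_{\tau\tau}=-Gm/r^2$ along the flow lines, with $m$ constant along them. On the compact part $u\le-\frac12$ of the flow tube of the ball, it is smooth and close to the flat flow. So the curve $\rho=1$ again consists of a spacelike segment $\Sigma$ with nondegenerate end points and two timelike arcs, and $\rho<1$ in its past. We use the same names for the perturbed objects as for the flat ones.

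By Lemma \ref{lem:flat}, there is a $K$ such that the flat solution is $(K/2)$-focusing on all cones sufficiently close to its point of implosion. Fix such a cone $u=u_0$. We take its boundary radius $R_0$ so small that Lemmas \ref{lem:focus} and \ref{lem:rob} apply with $\gamma=\frac12$, and that their error terms $O(R_0^{1/2})$ are less than $\delta$.

By Section 2, the perturbed solution exists and is close to the flat one in the following three regions:
\begin{itemize}
\item the domain of dependence of $\Sigma$;
\item the hard region with $u_-\le u\le u_0$ and $v\le v_+$;
\item the hard region with $v\ge v_+$, up to the ray containing $\mathscr S$.
\end{itemize}
The strict inequality of Lemma \ref{lem:flat}(1) holds on a compact set of labels. So in the first two regions $W$ exceeds $2$ by a margin independent of $a$, and $\mu=O(a^2)$. Proposition \ref{prop}(ii) then gives $\sigma>1$ off $\Sigma$. In the third region $\sigma>1$ off $N^+$, because $\sigma_s>0$ and $\sigma\ge1$ on the boundary. The inequalities \eqref{margin} persist, and so do those of Lemma \ref{lem:flat}(3) for $u\le u_0$. The data on $u=u_0$ are $K$-focusing.

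\emph{Step 2: the implosion.} By Lemma \ref{lem:focus}, the inner boundary reaches the center at a point $O$. We write $u_O$ for its retarded time. For small $a$ we have $0<\kappa=ac\le\frac12$. So $\mathscr D_{1/2}$ is a full rectangle. Lemma \ref{lem:rob}, applied with $u_1=u_0$, gives the solution for all $u<u_O$, up to an incoming ray $v=v_1$ at affine distance $R_0^2$ from $C^-$. In this rectangle $\sigma>1$ and $r_v>0$.

On the ray $v=v_1$ the quantities $r^{\pm1},\phi,\theta^\pm,M,r_u^{\pm1}$ are bounded independently of $a$. Moreover $(r(\phi-\phi_O))_u=Z_u+O(a^2)$, where $Z$ is formed with $\phi-\phi_O$. Hence, on that ray,
\begin{align}\label{alphaO}
\alpha^-=\phi_O+O(R_0^{1/2})+O(a^2)=-1+O(\delta).
\end{align}

\emph{Step 3: the strip $u_0\le u<u_O$, $v_1\le v\le v_+$.} Here and below, constants in terms $O(a^2)$ may depend on all the earlier parameters. As a bootstrap assumption, suppose that $r^{\pm1},\phi,\theta^\pm,M,r_u,r_v$ are bounded by a large constant independent of $a$. Then $f=O(a^2)$. So, up to errors $O(a^2)$, the functions $r_v$ and $\alpha^+$ are constant along incoming rays, and $r_u$ and $\alpha^-$ are constant along outgoing rays. In particular $r_v>0$, so $r(u,v)\ge r(u,v_1)$. The linear equation $\phi_v=r_v(\alpha^+-\phi)/r$ bounds $\phi$, and then $\theta^\pm$ and $M$ are bounded as well. For small $a$ this closes the bootstrap, and the solution exists in the whole strip.

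Differentiating $\alpha^+_u=-fr_u\theta^+$ in $v$ shows that $W$ changes by $O(a^2)$ along incoming rays. Proposition \ref{prop}(ii) gives $\sigma>1$ in the strip.

We now combine this with \eqref{alphaO} and Lemma \ref{lem:flat}(3). Let $\mathscr I$ be the part of the ray $v=v_+$ between $\mathscr S$ and $u=u_O$. On $\mathscr I$ the radius varies by $O(\delta)$, and
\begin{align}\label{incident}
-C\le\alpha^-\le\alpha^-|_{\mathscr S\cap\mathscr I}+C\delta .
\end{align}
Also $\alpha^-$ is a locally Lipschitz function of $r$ on $\mathscr I$. Across the ray issuing from $N^-$ this follows from Lemma \ref{lem:form}.

\emph{Step 4: the outer boundary.} It remains to solve in the hard region $\mathscr O$ to the future of $\mathscr S$ and $\mathscr I$, with $u<u_O$. We use Lemma \ref{lem:reg} in the Lipschitz class, with $t=v$, and we label the outgoing rays by the value of $s=-r$ on $\mathscr I$. These labels fill an interval of length $O(\delta)$.

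We make the following bootstrap assumptions. The quantities $r^{\pm1},\phi,\theta^\pm,M,\ell^{\pm1}$ are bounded by a large constant. The boundary stays in a small neighborhood of $E$, in which $1-\rho$ is bounded below, and it has $y>1$. Both the constant and the neighborhood are independent of $\delta$.

Then $f=O(a^2)$, so $\ell$ and $\alpha^-$ are constant along outgoing rays up to $O(a^2)$. On the boundary $z$ is bounded. By \eqref{ODE}, the quantities $t$, $V$ and $\phi_*$ therefore vary by $O(\delta)$ along it. Along each incoming ray in $\mathscr O$, the quantities $r,\phi,M,\theta^+$ vary by $O(\delta)$.

An incoming ray in $\mathscr O$ starts either at a point $P$ of $\mathscr S$ or on the boundary. In the second case we put $P=E$. In both cases $r,\phi,M$ differ by $O(\delta)$ along the ray from their values at $P$. By \eqref{incident}, $-\theta^-=\phi-\alpha^-$ is bounded above independently of the bootstrap constant, and
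\[
-\theta^-\ge-\theta^-(P)-C\delta .
\]
Recall that $\sigma^2=-(1-\mu)\theta^+\theta^-/r^2$. In the first case we obtain $\sigma^2\ge\sigma^2(P)-C\delta$. In the second case the ray starts with $\theta^+=Rx/\bar b$, where $\sqrt\rho\le x\le1$, and we obtain
\[
\sigma^2\ge(y\sqrt\rho)(E)-C\delta .
\]
On the boundary itself $y\ge y(E)-C\delta$. If $\delta$ is small, then \eqref{margin} shows that $\sigma>1$ in $\mathscr O$, and all the bootstrap assumptions are improved. So the outer boundary continues until it reaches $u=u_O$, which it does at a point within $O(\delta)$ of $E$.

\emph{Step 5: conclusion.} The rest of the region $u<u_O$ is filled by the original dust solution and its Schwarzschild exterior. It lies in the past of the curve $\rho=1$, so it is soft. We have now constructed the development for all $u<u_O$, and each part of the construction was unique. Everywhere $r_v>0$. Every outgoing cone leaves the matter at a radius greater than $2Gm$, and hence extends to infinity. The same is true of the limiting cone $u=u_O$, which therefore has finite Schwarzschild retarded time. This proves the first two statements.

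Along the inner boundary $\sigma^2=xy\ge y\sqrt\rho\to\infty$, because $\rho_O>0$. Every point of the cone $u=u_O$, its vertex included, has this entire boundary in its causal past. In a globally hyperbolic development, the part of the causal past of a point which lies to the future of the initial hypersurface is compact. So no point of the cone belongs to a development with locally bounded density, and the development constructed is maximal.

Finally, consider the incoming null geodesics which start far out on a fixed outgoing cone, normalized so that $dr=-1$ on their tangents. They reach $u=u_O$ in uniformly bounded affine length. Thus future null infinity is incomplete in the sense of \cite{C99b}.
\end{proof}

\end{document}
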